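# Complete invariants and gap stability for symmetric quantum spin chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bachmann and Nachtergaele showed that the symmetry representation carried by the ground states is constant in a symmetric gapped phase. We prove the converse in one dimension, without ancillas and without assuming frustration-freeness, for compact symmetry groups with semisimple or zero Lie algebra. On the half-chain, the projective edge representation is a complete invariant. On the full chain, the class of the excess spin representation is a complete invariant. We also prove that the gap of every periodic chain with a unique gapped ground state is stable under small extensive perturbations. It follows that periodic finite-range chains are classified by paths that are themselves periodic and of finite range.

## 1. Results

### Setting

Let $\Gamma$ be $\mathbb Z$ or $\mathbb N=\{1,2,\dots\}$, with $\mathbb C^d$, $d\ge2$, at each site. Write $\mathcal A_X$ for the quasi-local algebra of $X\subset\Gamma$. Intervals are finite, and $I^r$ is the set of sites within distance $r$ of $I$.

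An *interaction* assigns a self-adjoint $\Phi(I)\in\mathcal A_I$ to each interval, with
$$\|\Phi\|_\mu=\sup_I e^{\mu|I|}\|\Phi(I)\|<\infty\quad\text{for some }\mu>0 .$$
The interactions of [BN] take this form when their terms are grouped by convex hull. Put $[\Phi,A]=\sum_I[\Phi(I),A]$, and let $\tau_t$ be the dynamics. A state $\chi$ is a *ground state* if $\chi(A^*[\Phi,A])\ge0$ for all local $A$. "Unique ground state" always means unique among all such states.

A *gapped system* consists of an interaction $\Phi$, an irreducible representation $\pi$ on a Hilbert space $\mathcal H$, and a self-adjoint $H$ implementing $\tau_t$ in $\pi$, such that
$$\operatorname{spec}H\subset\{0\}\cup[\gamma,\infty),\qquad\gamma>0,\qquad 1\le k:=\dim\mathcal G<\infty,\qquad\mathcal G:=\ker H .$$
On $\mathbb Z$ we require $k=1$. Unitarily equivalent systems are identified, and we usually omit $\pi$ from the notation.

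The symmetry group is a closed subgroup $G\subset PU(d)$ whose Lie algebra is semisimple or zero. It acts on-site by automorphisms $\theta_g$. Finite groups are included, and an $SU(2)$-invariant spin-$S$ chain has $G=SO(3)$. A system is *symmetric* if each $\Phi(I)$ is invariant and $\theta_g$ preserves the set of vector states given by $\mathcal G$. Its invariant is defined as follows.

* **On $\mathbb N$**, the unitaries implementing $\theta_g$ preserve $\mathcal G$. The invariant is the resulting *edge representation* $u:G\to PU(k)$, up to conjugacy.
* **On $\mathbb Z$**, one has $\mathcal H=\mathcal H_{\le0}\otimes\mathcal H_{>0}$ (Lemma 3). The symmetry of the right half-chain is implemented by a projective representation on $\mathcal H_{>0}$, the *excess spin* representation. The invariant is its class $\operatorname{ind}\in H^2(G,U(1))$, in Borel cohomology.

A *gapped path* is a family of symmetric gapped systems, $s\in[0,1]$, with common $\gamma$ and $k$, satisfying two continuity conditions. First, $\Phi_s$ is continuous in some norm $\|\cdot\|_\mu$. Second, for some orthonormal bases $e_i(s)$ of $\mathcal G_s$, all matrix elements $\langle e_i(s),\pi_s(A)e_j(s)\rangle$ are continuous.

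**Theorem A (complete invariants).** *For two symmetric gapped systems on the same $\Gamma\in\{\mathbb Z,\mathbb N\}$, the following are equivalent.*

1. *They are joined by a gapped path.*
2. *Their invariants agree.*
3. *They are joined by a gapped path with $\Phi_s$ smooth in some norm $\|\cdot\|_\nu$, $\pi_s=\pi_0\circ\alpha_s$ and $\mathcal G_s=\mathcal G_0$. Here $\alpha_s$ is generated by an invariant, exponentially decaying, time-dependent interaction.*

*Every value of the invariant occurs.*

A *limit interaction* of $\Phi$ on $\mathbb Z$ is a termwise limit of translates of $\Phi$ by $x_n$, with $|x_n|\to\infty$. Consider the condition

**(U)** every limit interaction of $\Phi$ has a unique ground state.

For periodic $\Phi$, this just says that $\Phi$ has a unique ground state.

**Theorem B (stability).** *Let a gapped system on $\mathbb Z$ satisfy (U). No symmetry is assumed. For every $\nu>0$ there are $\varepsilon,\gamma'>0$ such that, whenever $\|\Psi\|_\nu\le\varepsilon$, the interaction $\Phi+\Psi$ has a unique ground state, with gap at least $\gamma'$.*

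**Theorem C (finite-range classification).** *Let two invariant, periodic, finite-range interactions on $\mathbb Z$ have unique gapped ground states. Their indices agree if and only if they are joined by a smooth path of invariant interactions with a common period, a common finite range, unique ground states and a uniform gap.*

For example, every such $SU(2)$-invariant spin-1 chain with half-integer excess spin is joined in this way to the AKLT chain.

### Previous results and what is new

**Edges.** The main theorem of [BN] says that the representation on the linear span of the ground states is constant in a phase. On $\mathbb N$ this representation is $u\otimes\bar u$.

* For $SO(3)$ it determines $u$, because the character of the lift of $u$ to $SU(2)$ is real, analytic and positive at the identity. Theorem A then shows that the invariant of [BN] is complete.
* For $PU(3)$ it must be refined as above. The edge representations $\mathbf 3$ and $\bar{\mathbf 3}$ give different phases with the same $u\otimes\bar u$.

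Completeness of edge data was known for translation-invariant frustration-free chains without symmetry, by Bachmann and Ogata [BO] and Ogata [O1].

**Bulk.** The classification of matrix product states is due to [CGW, SPC]. Ogata defined the index for general gapped chains, using Matsui's split property [M], and proved its invariance; see [O2], and [R] for Lie groups. With ancillas allowed, the index classifies invertible states for finite groups [KSY] and short-range entangled states for compact groups [CDJ]. De Roeck, Fraas and Carvalho [DFC] proved that gapped ground states of finite-range chains are short-range entangled.

The best previous result is therefore the combination of [DFC] and [CDJ]. It classifies the ground states of finite-range chains up to ancillas and quasi-local evolutions. Theorem A removes the ancillas, allows exponential tails and classifies edges. Theorem C gives Hamiltonian paths of strictly finite range. The case of Proposition 8 with $G$ trivial, $\Gamma=\mathbb Z$ and finite range is the theorem of [DFC].

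**Stability.** The general stability theorems known to me require a frustration-free reference model [BHM, MZ, NSY2] or a quasi-free one [DS]. Theorem B requires neither.

**Scope.** Gaps here are infinite-volume gaps. I do not claim the open-boundary finite-volume gaps used in [BN, BO, O1] along the constructed paths, and the period in Theorem C may be larger than the original periods. A restriction on $G$ is necessary. For $U(1)$ rotations of spin $1/2$, the two fully polarized states have trivial index, but each is fixed by every invariant evolution.

## 2. Standard tools

The letters $C,c$ denote positive constants that may change from line to line.

**Lieb–Robinson bound** [NSY1]. For $A\in\mathcal A_I$ and $B\in\mathcal A_{(I^r)^c}$,
$$\|[A,\tau_t(B)]\|\le C(e^{v|t|}-1)e^{-cr}\|A\|\|B\|. \tag{1}$$
The constants depend only on $\mu$ and $\|\Phi\|_\mu$. Local observables form a core for the generator of $\tau$.

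**Transforming interactions** [NSY1]. Let $\mathbb E_J$ be the normalized partial trace onto $\mathcal A_J$. Call an automorphism $\sigma$ *quasi-local* if
$$\|(1-\mathbb E_{I^r})\sigma^{\pm1}(A)\|\le C|I|e^{-cr}\|A\|\qquad(A\in\mathcal A_I). \tag{2}$$
Define $\sigma\Phi$ by assigning $(\mathbb E_{I^r}-\mathbb E_{I^{r-1}})\sigma(\Phi(I))$ to $I^r$ and summing over $I$ and $r\ge0$, with $\mathbb E_{I^{-1}}=0$. Then $\|\sigma\Phi\|_\nu\le C\|\Phi\|_\mu$ for some $\nu>0$. The interaction $\sigma\Phi$ generates $\sigma\tau_t\sigma^{-1}$, since the generators agree on local observables. It is invariant if $\Phi$ is invariant and $\sigma$ commutes with $\theta$.

If $K_s$ is a smooth family of interactions in some $\|\cdot\|_\nu$, the flow $\partial_s\alpha_s=\alpha_s\circ i[K_s,\cdot]$ is strongly continuous and uniformly quasi-local. Moreover, $s\mapsto\alpha_s^{-1}\Phi$ is smooth in some $\|\cdot\|_{\nu'}$. Indeed, $\partial_s\alpha_s^{-1}(A)=-i[K_s,\alpha_s^{-1}(A)]$. Each commutator with $K_s$ or one of its derivatives changes a bound of the form (2), with $c\le\nu$, only by a polynomial factor in $|I|+r$.

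**Spectral flow** [BMNS, NSY1]. On an interval $\Lambda$, let $H(s)=\sum_I(\Phi+s\Psi)(I)$, with $\|\Phi\|_\nu\le M$ and $\|\Psi\|_\nu\le1$. Suppose the lowest eigenvalue is simple, with gap at least $g$, for $0\le s\le s_*\le1$. Then there are unitaries $U_s$ taking the ground state of $H(0)$ to that of $H(s)$. They solve $\partial_sU_s=iD_sU_s$, where $D_s=\sum_I D_s(I)$ and $\|D_s(I)\|\le C_m\|\Psi\|_\nu|I|^{-m}$ for all $m$. They satisfy (2) with superpolynomial in place of exponential decay. Integrating $\partial_s(U_s^*H(0)U_s)=U_s^*\,i[H(0),D_s]\,U_s$ therefore gives
$$U_s^*H(s)U_s-H(0)=\sum_Iw_s(I),\qquad w_s(I)\in\mathcal A_I,\quad\|w_s(I)\|\le C\|\Psi\|_\nu|I|^{-5}. \tag{3}$$
The constants depend on $\nu,M,g$, but not on $\Lambda$.

**Operator algebras.** Two factor states whose norm distance on $\mathcal A_{[-r,r]^c}$ tends to zero are quasi-equivalent [BR, Cor. 2.6.11]. The ground states form a face of the state space [BR, Thm. 5.3.37]. We use Kaplansky's density theorem without comment to extend norm estimates to weak closures.

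## 3. Decoupling of half-chains

Fix a gapped system. On $\mathbb Z$, let $\Omega$ be its ground state vector. On $\mathbb N$, add a reference site $0$ carrying $\bar{\mathcal G}$, and put
$$\Omega=k^{-1/2}\sum_i\bar e_i\otimes e_i .$$
Also add one-dimensional sites at all $x<0$. The reference site is only a bookkeeping device, and no gate or interaction on our paths will act on it.

In both cases $\Omega$ defines a pure state $\omega$ on a chain indexed by $\mathbb Z$, with site dimensions at most $D=\max(d,k)$. It is invariant if the system is symmetric. Write $\rho_X$ for its reduced density matrices. For $\Gamma=\mathbb Z$, all constants in this section depend only on $d,\mu,\|\Phi\|_\mu,\gamma$.

**Lemma 1.** *There is $\eta(r)=C_0e^{-c_0r}$ such that, for $\chi=\omega$ and for the doubled chain $\chi=\omega\otimes\omega$,*
$$|\chi(AB)-\chi(A)\chi(B)|\le\eta(r)\|A\|\|B\|$$
*whenever $A$ is supported in an interval $I$ and $B$ outside $I^r$.*

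*Proof.* This is the clustering argument of [HK, NS]. First take $A,B$ of norm one on the physical chain, and let $P$ project onto $\mathcal G$. Put
$$f(E)=\tfrac12\big[1+\operatorname{erf}\big(\tfrac{\sqrt r}{2}(E-\tfrac\gamma2)\big)\big].$$
Then
$$PAf(H)BP-PBf(-H)AP=\frac1{2\pi i}\int e^{-t^2/r-i\gamma t/2}\,P[A,\tau_t(B)]P\,\frac{dt}t .$$
Use (1) for $|t|\le br$, with $b$ small, and the Gaussian for $|t|>br$. The integral is $O(e^{-cr})$. Also $f$ is within $e^{-\gamma^2r/16}$ of $0$ on $(-\infty,0]$ and of $1$ on $[\gamma,\infty)$. Hence
$$\|PA(1-P)BP\|\le Ce^{-cr}. \tag{4}$$
This settles $\chi=\omega$ on $\mathbb Z$.

On $\mathbb N$, irreducibility and $k<\infty$ give local observables whose compressions to $\mathcal G$ are the matrix units. Let $B$ be a contraction supported in $(r,\infty)$. By (4) and its adjoint, $PBP$ commutes with the matrix units up to $Ce^{-cr}$, so it is within $Ce^{-cr}$ of a scalar. Expanding in matrix units at site $0$ extends (4) to the enlarged chain. There, either $A$ is scalar or one of $A,B$ is supported in $(r,\infty)$. The claim for $\omega$ follows.

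Two copies of a gapped system form a gapped system, which gives the claim for $\omega\otimes\omega$. ∎

The next lemma is a form of the area law [H]. We include a short proof that covers exponentially decaying interactions. Its pigeonhole step is taken from [H, BH].

**Lemma 2.** *There is $q_0>0$ such that $q(I):=\operatorname{Tr}\rho_I^2\ge q_0$ for all intervals $I$.*

*Proof. Step 1.* Let $\mathcal I$ be the mutual information between an interval $X$ and $X^r\setminus X$. We claim that
$$e^{-\mathcal I}\le q(X)^{1/2}+\eta(r). \tag{5}$$
Put $\rho=\rho_{X^r}$ and $\sigma=\rho_X\otimes\rho_{X^r\setminus X}$. Let $Z\in\mathcal A_X$ be diagonal in an eigenbasis of $\rho_X$, with independent uniform signs. These operators form a group and commute with $\sigma$. Jensen's inequality gives $e^{-\mathcal I/2}\le\operatorname{Tr}\rho^{1/2}\sigma^{1/2}$. Averaging over $Z$ and applying Cauchy–Schwarz gives
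$$e^{-\mathcal I}\le\|\mathbb E\,Z\rho^{1/2}Z\|_2^2=\mathbb E\operatorname{Tr}(\rho^{1/2}Z\rho^{1/2}Z).$$
The last trace equals $\langle\Omega,ZZ'\Omega\rangle$. Here $Z'$ is the contraction outside $X^r$ whose matrix in the Schmidt basis is the transpose of that of $Z$. By Lemma 1 the trace is at most $|\omega(Z)|+\eta(r)$. Since $\mathbb E|\omega(Z)|^2=q(X)$, (5) follows.

*Step 2.* Put $a=c_0/8$. Choose $r_0$ with $\eta(r)\le e^{-4ar}/64$ for $r\ge r_0$. Choose an integer $m\ge6\log D/a$, and put $L=3^mr_0$. If $|I|<3L$, then $q(I)\ge D^{-3L}$.

Otherwise, consider the two end segments of $I$ of length $L$. Divide both into blocks of length $3^jr_0$, and let $s_j$ be the sum of the entropies of all these blocks. Since $0\le s_j\le2L\log D$, some $j<m$ has $s_j-s_{j+1}\le aL/3$. Put $r=3^jr_0$.

The difference $s_j-s_{j+1}$ is a sum of nonnegative subadditivity deficits, one for each triple of blocks. Each end segment contains $L/(3r)$ triples, so each contains a triple with deficit at most $ar$. Let $X_1,X_2$ be the middle blocks of these two triples. The deficit bounds the mutual information in (5), so $q(X_i)\ge e^{-2ar}/4$.

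*Step 3.* Let $M$ be the interval between $X_1$ and $X_2$, so that $M^r=X_1\cup M\cup X_2$. Let $S_Y$ swap the two copies on $Y$. Then $q(Y)=(\omega\otimes\omega)(S_Y)$. The total swap fixes $\Omega\otimes\Omega$, so $S_{X_1}S_{X_2}$ and $S_MS_{(M^r)^c}$ have the same expectation. Two applications of Lemma 1 give
$$q(X_1)q(X_2)-\eta(r)\le q(X_1\cup X_2)\le q(M)+\eta(r).$$
Thus $q(M)\ge e^{-4aL}/32$. Finally $|I\setminus M|\le2L$, so $q(I)\ge D^{-2L}q(M)$. ∎

Call a state $\psi$ *$(\ell,\epsilon)$-decoupled* if, for every $x$, its restriction to $\mathcal A_{\le x}\otimes\mathcal A_{>x+\ell}$ is within $\epsilon$ in norm of the product of its marginals. Applying this three times shows that its restriction to $\mathcal A_I\otimes\mathcal A_{(I^\ell)^c}$ is within $3\epsilon$ of the product of its marginals.

Call a pure state *split* if its GNS space factorizes as $\mathcal H_{\le x}\otimes\mathcal H_{>x}$, with each half-chain acting irreducibly on its factor.

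**Lemma 3.** *For every $\ell$, the state $\omega$ is $(\ell,\epsilon(\ell))$-decoupled, with $\epsilon(\ell)=Ce^{-c\ell}$. It is split, and $\|\rho_{\le x}\|\ge q_0$ for every $x$.*

*Proof.* Let $\xi\otimes\xi'$ be a leading Schmidt pair of $\Omega$ for $I^s$ and its complement. Its weight is at least $q_0$. Lemma 1 with $B=|\xi'\rangle\langle\xi'|$ shows that the state of $\xi$ is within $\eta(s)/q_0$ of $\omega$ on $\mathcal A_I$. The support projection $Q\in\mathcal A_I$ of that restricted state has rank at most $D^{2s}$, and $\omega(1-Q)\le\eta(s)/q_0$.

For a contraction $T\in\mathcal A_I\otimes\mathcal A_{(I^\ell)^c}$, replace $T$ by $QTQ$ and expand in matrix units of $Q\mathcal A_IQ$. This gives
$$|(\omega-\omega_I\otimes\omega_{(I^\ell)^c})(T)|\le4\sqrt{\eta(s)/q_0}+D^{4s}\eta(\ell).$$
Take $s=\lfloor c_0\ell/(8\log D)\rfloor$ and let $I$ increase to $(-\infty,x]$. This proves decoupling.

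The two half-chain von Neumann algebras commute and generate all bounded operators, so they are factors. By decoupling, $\omega$ is quasi-equivalent to $\omega_{\le x}\otimes\omega_{>x}$. Both factors are therefore of type I, and $\omega$ is split.

Finally, $\rho_{(x,y]}$ has the same nonzero spectrum as the density matrix of its complement. Hence $q_0\le\|\rho_{\le x}\|\|\rho_{>y}\|+\epsilon(y-x)$. Let $y\to\infty$. ∎

## 4. Dimer states and symmetric gates

### Cells

The space $R=(\mathbb C^d)^{\otimes d}$ is a linear representation of $G$. It contains $\mathbb C^d\otimes\overline{\mathbb C^d}$, which is faithful, self-conjugate and contains the trivial representation. By Peter–Weyl, each irreducible representation occurs in all high powers of $R$. Its multiplicity tends to infinity, because $R^{\otimes2}$ contains the trivial representation at least twice.

By Weyl's dimension formula, our assumption on $G$ implies that there are only finitely many irreducible representations of each dimension. Thus all high powers of $R$ contain every linear representation up to any prescribed dimension.

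Let the system be symmetric. On $\mathbb N$, put $V=\mathcal G$. On $\mathbb Z$, let $V$ be any finite-dimensional projective representation of class $\operatorname{ind}$; every class of a compact group has one. Group the physical sites into *cells* of $n$ sites, with $2d\mid n$. Take $n$ so large that the cell space $\mathfrak h$ contains every linear representation of dimension at most $(\dim V)^2/q_0$.

From now on positions label cells, and the reference site is a cell by itself. Lemma 3 remains true with the same $q_0$.

### The dimer state

Fix a copy of $V\otimes\bar V$ in $\mathfrak h$, written $V_x\otimes\bar V_x$ at cell $x$. The reference cell consists of $\bar V_0$ alone. Call the canonical invariant maximally entangled vector of $\bar V_x\otimes V_{x+1}$ the *singlet*. Let $p_x\in\mathcal A_{[x,x+1]}$ project onto
$$V_x\otimes(\text{singlet})\otimes\bar V_{x+1}.$$
The $p_x$ are invariant and commute. Put $\Pi_{[a,b]}=p_a\cdots p_{b-1}$.

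There is exactly one state $\varphi$ with $\varphi(p_x)=1$ for all $x$, and it is therefore pure. It satisfies
$$\Pi_{[a,b]}A\,\Pi_{[a,b]}=\varphi(A)\Pi_{[a,b]}\qquad(A\in\mathcal A_{(a,b)}). \tag{6}$$
Let $\Phi^V$ be the interaction with terms $1-p_x$, omitting $x=0$ when $\Gamma=\mathbb N$. These are commuting projections, so $\Phi^V$ defines a symmetric gapped system with gap at least $1$. On $\mathbb Z$ its index is $[V]$. On $\mathbb N$ its ground space is the unpaired factor $V_1$. Since any $V$ can be used in this construction, every value of the invariant occurs.

In the GNS space of a split state we suppress the singlets and write
$$\operatorname{Ran}\Pi_{[a,b]}=X_a^-\otimes X_b^+,\qquad X_a^-=\mathcal H_{<a}\otimes V_a,\qquad X_b^+=\bar V_b\otimes\mathcal H_{>b}.$$
For an invariant state, the representation of $G$ fixing the GNS vector acts here by product unitaries.

For $\omega$, the choice of $V$ lets us fix the phases of the half-chain implementers so that $\bar V\otimes\mathcal H_{>0}$ is a linear representation. Then $\mathcal H_{\le0}\otimes V$ is also linear, because the tensor product of the two is. Since cells carry linear representations, all $X_a^-$ and $X_b^+$ carry compatible linear representations.

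### Two lemmas on unitaries

**Lemma 4.** *Let $U$ be a unitary and $P$ a projection in a finite-dimensional $C^*$-algebra. The algebra contains a unitary $U'$ with $U'P=UP$ and $\|U'-1\|\le8\|(U-1)P\|$.*

*Proof.* Put $\kappa=\|(U-1)P\|$. If $\kappa\ge1/4$, take $U'=U$. Otherwise put $X=UP+(1-UPU^*)(1-P)$. Then $\|X-1\|\le2\kappa$ and $X^*XP=P$. The unitary $U'=X|X|^{-1}$ satisfies $U'P=UP$ and $\|U'-1\|\le4\kappa$. ∎

**Lemma 5.** *Let $\psi$ be pure and invariant, with GNS vector $\Omega$.*

*(a) Suppose the functionals of two invariant vectors $\zeta_1,\zeta_2$ differ by at most $\epsilon$ on $\mathcal A_{I^c}$. Then some invariant unitary $U\in\mathcal A_I$ has $\|U\zeta_1-\zeta_2\|\le\sqrt\epsilon$.*

*(b) Suppose $\psi$ is $(\ell,\epsilon)$-decoupled. Let $U\in\mathcal A_I$ be an invariant unitary, and put $\kappa=\|U\Omega-\Omega\|$. Then some invariant unitary $U'\in\mathcal A_{I^\ell}$ has*
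$$\|U'-1\|\le8(\kappa+\epsilon^{1/4}),\qquad\|U'\Omega-U\Omega\|\le7\epsilon^{1/4}.$$

*Proof.* (a) This is Uhlmann's theorem with symmetry. Let $\sigma_1,\sigma_2$ be the reduced density operators outside $I$. The operator $M=\operatorname{Tr}_{I^c}|\zeta_1\rangle\langle\zeta_2|$ is invariant. Polar decomposition in the fixed-point algebra gives an invariant unitary $U$ with
$$\langle\zeta_2,U\zeta_1\rangle=\|M\|_1=\|\sigma_1^{1/2}\sigma_2^{1/2}\|_1\ge\operatorname{Tr}\sigma_1^{1/2}\sigma_2^{1/2}.$$
By the Powers–Størmer inequality, $\|U\zeta_1-\zeta_2\|^2\le\|\sigma_1^{1/2}-\sigma_2^{1/2}\|_2^2\le\|\sigma_1-\sigma_2\|_1$.

(b) Put $X=U-1$. By decoupling, the functionals of $X\Omega$ and $\kappa\Omega$ differ by at most $12\epsilon$ outside $I^\ell$. Part (a) gives an invariant unitary $Y\in\mathcal A_{I^\ell}$ with $\|(X-\kappa Y)\Omega\|\le\sqrt{12\epsilon}$. Let $P$ be the spectral projection of $|X-\kappa Y|$ for $[0,\epsilon^{1/4}]$. Then
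$$\|(1-P)\Omega\|\le\sqrt{12}\,\epsilon^{1/4},\qquad\|XP\|\le\kappa+\epsilon^{1/4}.$$
Apply Lemma 4 in the fixed-point algebra of $\mathcal A_{I^\ell}$. ∎

## 5. Deforming the ground state to the dimer state

We cut the state with Schmidt vectors, as in [KSY], and correct the errors at increasing scales, in the spirit of [RWW].

In Lemmas 6 and 7, $\psi$ is a pure, invariant, split, $(\ell,\epsilon)$-decoupled state with GNS vector $\Omega$, and $\ell\ge1$. When $\Gamma=\mathbb N$, we assume its marginal on cell $0$ is maximally mixed. Constants depend only on $q_0$ and $\dim V$.

Let $J=[a,b]$ with $b=a+2\ell$, and with $a\ge10\ell$ when $\Gamma=\mathbb N$. A *cut at $J$* is an invariant unit vector
$$\zeta=\zeta_-\otimes\zeta_+\in X_a^-\otimes X_b^+$$
whose state is within $C\epsilon$ of $\psi$ outside $J^{2\ell}$.

**Lemma 6.** *(a) If $\psi=\omega$, there is a cut at $J$ with both $\zeta_\pm$ invariant.*

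*(b) If $\kappa:=\|(1-\Pi_J)\Omega\|+\epsilon\le1/100$, there is a cut at $J$ with $\|\zeta-\Omega\|\le C\sqrt\kappa$. On $\mathbb Z$, it follows that $\psi$ has index $[V]$.*

*Proof.* By decoupling, it suffices to compare $\zeta_-$ with $\psi$ to the left of $J^{2\ell}$, and $\zeta_+$ with $\psi$ to the right. We use the following consequence of decoupling, and its mirror image. For a projection $Q$ on $\mathcal H_{>x}$,
$$\big\|\big(\psi(\,\cdot\,Q)/\psi(Q)-\psi\big)|_{\mathcal A_{\le x-\ell}}\big\|\le\epsilon/\psi(Q). \tag{7}$$

(a) Let $F$ be the top eigenspace of $\rho_{\le a-2}$. It is invariant, and $\dim F\le1/q_0$. The conjugate of the linear representation $F\otimes V_a$ embeds in the cell $a-1$. Let $\zeta_-$ be the invariant maximally entangled vector between these two spaces.

Its marginal on $\mathcal H_{\le a-2}$ is the normalized trace on $F$. This equals $\psi(\,\cdot\,Q)/\psi(Q)$, where $Q$ projects onto the top eigenspace of $\rho_{>a-2}$. Since $\psi(Q)\ge q_0$, (7) applies. Construct $\zeta_+$ in the same way.

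(b) Put $\Omega'=\Pi_J\Omega/\|\Pi_J\Omega\|$, so that $\|\Omega'-\Omega\|\le2\kappa$. By decoupling between $(-\infty,a]$ and $[b,\infty)$, the pure state $\Omega'$ on $X_a^-\otimes X_b^+$ is within $13\kappa$ of the product of its marginals. Let $\lambda_1\ge\lambda_2\ge\cdots$ be its Schmidt weights. Testing on $|\Omega'\rangle\langle\Omega'|$ gives $1-\sum_i\lambda_i^3\le13\kappa$. Hence $\lambda_1\ge1-13\kappa>1/2$.

The leading Schmidt term is therefore unique, and so invariant. Its normalization $\zeta$ satisfies $\|\zeta-\Omega\|\le C\sqrt\kappa$. It is proportional to $Q\Omega$, where $Q=|\zeta_+\rangle\langle\zeta_+|\,\Pi_J$ acts on $\mathcal H_{\ge a}$ and $\psi(Q)\ge1/4$. So (7) applies on the left, and likewise on the right.

Finally, $\zeta_+$ spans an invariant line in the projective representation $\bar V\otimes\mathcal H_{>b}$. That representation thus has trivial class, so the index is $[V]$. ∎

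Define the *defect* $\delta(\psi)=\sup_x\psi(1-p_x)^{1/2}$. Note that $\|(1-\Pi_I)\Omega\|\le|I|\,\delta(\psi)$.

**Lemma 7.** *There is $c_*>0$ with the following property. Suppose that either*

*(a) $\psi=\omega$ and $\epsilon\le c_*$, or*

*(b) $\kappa:=\ell\,\delta(\psi)+\epsilon\le c_*$.*

*Then there is a depth-two circuit $\beta$ of invariant gates, each acting on at most $10\ell$ consecutive physical cells, with*
$$\delta(\psi\circ\beta)\le C\epsilon^{1/4}.$$
*In case (b), every gate is within $C\kappa^{1/4}$ of the identity. If $\Gamma=\mathbb Z$ and $\psi$ is $10\ell$-periodic, so is the circuit.*

The new defect depends on $\epsilon$ alone, and not on the old defect.

*Proof.* Put $J_j=[a_j,b_j]=[10\ell j,10\ell j+2\ell]$ for $j\in\Gamma$. Take cuts $\zeta^j$ from the corresponding part of Lemma 6.

*First layer.* Lemma 5(a), followed by Lemma 5(b), gives invariant unitaries $U_j$ on the disjoint intervals $J_j^{3\ell}$ with
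$$\|U_j\Omega-\zeta^j\|\le C\epsilon^{1/4}. \tag{8}$$
In case (b), also $\|U_j-1\|\le C\kappa^{1/4}$.

*Second layer.* Consider the projections onto $\zeta_-^j\otimes X_{b_j}^+$ and onto $X^-_{a_{j+1}}\otimes\zeta_+^{j+1}$. They are invariant and act on $\mathcal H_{\le b_j}$ and $\mathcal H_{\ge a_{j+1}}$ respectively, so they commute. The first commutes with $U_{j+1}$ and the second with $U_j$. By (8), each fixes $U_jU_{j+1}\Omega$ up to $C\epsilon^{1/4}$. Applying both and normalizing gives an invariant vector $\zeta_-^j\otimes\xi\otimes\zeta_+^{j+1}$ with
$$\|U_jU_{j+1}\Omega-\zeta_-^j\otimes\xi\otimes\zeta_+^{j+1}\|\le C\epsilon^{1/4}, \tag{9}$$
where
$$\xi\in\mathcal K_j:=\bar V_{b_j}\otimes\mathcal H_{(b_j,a_{j+1})}\otimes V_{a_{j+1}}.$$
Let $\xi_0\in\mathcal K_j$ be the product of singlets.

The vector $\xi$ is invariant. In case (a), this holds because both outer factors are invariant. In case (b), $\xi$ spans an invariant line. The vectors in (9) are within $C\kappa^{1/4}$ of $\Omega$, which $\Pi_{[b_j,a_{j+1}]}$ fixes up to $C\kappa$. After a change of phase, $\|\xi-\xi_0\|\le C\kappa^{1/4}<1$. So $\xi$ is not orthogonal to the invariant vector $\xi_0$, and its character is trivial.

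Choose an invariant unitary $T_j$ on $\mathcal K_j$ with $T_j\xi=\xi_0$. By Lemma 4 we may assume $\|T_j-1\|\le8\|\xi-\xi_0\|$. Extend it to the cells $[b_j,a_{j+1}]$ as $1\otimes T_j\otimes1$ on $V_{b_j}\otimes\mathcal K_j\otimes\bar V_{a_{j+1}}$, and as the identity on the orthogonal complement.

*The edge gate.* On $\mathbb N$ we also need a gate $T_0$, acting trivially on cell $0$. Put $\mathcal L=\mathcal H_{(0,a_1)}\otimes V_{a_1}$ and $\xi=\zeta_-^1\in\bar V_0\otimes\mathcal L$. Let $\xi_0$ again be the product of singlets. As above, $\xi$ is invariant, and in case (b) it is within $C\kappa^{1/4}$ of $\xi_0$ after a change of phase.

Write $\xi=k^{-1/2}\sum_i\bar e_i\otimes ve_i$ with an intertwiner $v:V\to\mathcal L$, and define the isometry $v_0$ from $\xi_0$ likewise. The marginal of $\xi$ on cell $0$ is within $C\epsilon$ of maximally mixed, so $\|v^*v-1\|\le C\epsilon$. Replace $v$ by its polar isometry, at a cost $C\epsilon$. The invariant partial isometry $v_0v^*$ extends to an invariant unitary $T_0$ on $\mathcal L$ with $T_0v=v_0$. By Lemma 4 we may assume $\|T_0-1\|\le8\|v-v_0\|$. Extend $T_0$ to the cells $[1,a_1]$ as before.

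*The defect.* The $T_j$ have disjoint supports. Let $\psi\circ\beta$ be the state obtained by applying all $U_j$ and then all $T_j$.

* If $a_j\le x<b_j$, then $p_x$ commutes with all second-layer gates, and (8) bounds its defect.
* If $b_j\le x<a_{j+1}$, only $T_j,U_j,U_{j+1}$ affect $p_x$, and (9) bounds its defect.
* On $\mathbb N$, if $0\le x<a_1$, only $T_0$ and $U_1$ affect $p_x$, and (8) applies.

In the periodic case, choose $\zeta^0,U_0,T_0$ and translate them. ∎

**Proposition 8.** *There is a family $K_s$, $s\in[0,1]$, of invariant interactions on the physical chain, smooth in some $\|\cdot\|_\nu$, whose flow satisfies $\omega\circ\alpha_1=\varphi$.*

*For each $s'<1$, the automorphisms $\alpha_s$ with $s\le s'$ are circuits of bounded depth and range. If $\Gamma=\mathbb Z$ and $\omega$ is invariant under translation by one cell, these circuits have a common period.*

*Proof.* Take $\ell_0$ large and even. Put $\ell_m=100^m\ell_0$ and $\epsilon_m=\epsilon(\ell_m/2)$. Define $\psi_0=\omega$ and $\psi_{m+1}=\psi_m\circ\beta_m$, where $\beta_m$ comes from Lemma 7 at scale $\ell_m$. We use case (a) for $m=0$ and case (b) afterwards, and check the hypotheses inductively.

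The first $m$ circuits enlarge supports by at most $20\sum_{i<m}\ell_i<\ell_m/4$ on each side. Hence $\psi_m$ is $(\ell_m,\epsilon_m)$-decoupled. It is pure and invariant, and it is split by the argument of Lemma 3. Its marginal on the reference cell is unchanged. For $m\ge1$,
$$\ell_m\delta(\psi_m)+\epsilon_m\le C\ell_m\epsilon_{m-1}^{1/4}+\epsilon_m\le Ce^{-c\ell_m}.$$
This is at most $c_*$ for all $m\ge 1$ if $\ell_0$ is large.

Thus $\delta(\psi_m)\to0$. Each gate of $\beta_m$ equals $e^{-ih}$, where $h$ is invariant, acts on at most $10\ell_m$ cells and has $\|h\|\le Ce^{-c\ell_m}$.

Number all layers consecutively, $i=0,1,\dots$. Run layer $i$ during $[1-2^{-i},1-2^{-i-1}]$, multiplying its generators by a rescaled smooth bump function of integral one. For a layer of $\beta_m$,
$$\|\partial_s^jK_s\|_\nu\le C_j\,4^{m(j+1)}e^{(10\nu-c)\ell_m}.$$
For $\nu<c/10$ this tends to zero as $m\to\infty$, for each $j$. So $K_s$ extends smoothly to $s=1$. By strong continuity, $\omega\circ\alpha_1=\lim_m\psi_m$. This state has defect zero, so it is $\varphi$. ∎

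## 6. Proof of Theorem A

The implication (3)⇒(1) is immediate, and all values of the invariant were realized in Section 4.

**(2)⇒(3).** Use the same $V$, the same cells and the same dimer system for both systems. It suffices to join each of them to this dimer system.

First follow $(\alpha_s^{-1}\Phi,\ \pi\circ\alpha_s,\ H)$. This is a smooth symmetric path with constant spectrum and kernel. Since $\omega\circ\alpha_1=\varphi$, uniqueness of the GNS representation identifies $\pi\circ\alpha_1$ with the dimer representation, and $\mathcal G$ with the kernel of the dimer Hamiltonian $H^V$. On $\mathbb N$ the identifying unitary commutes with the algebra of the reference cell, so it acts on the physical space alone.

Next follow $(1-t)\alpha_1^{-1}\Phi+t\Phi^V$ in this representation. Fix a unit vector $e\in\mathcal G$. Its state is stationary for each $t$. The corresponding GNS Hamiltonian $H_t$ has the vectors $Ae$, with $A$ local, as a core, and there it equals $(1-t)H+tH^V$. Hence $H_t\ge\min(\gamma,1)(1-P)$, where $P$ projects onto $\mathcal G$. Its range is orthogonal to $\mathcal G$, so $\ker H_t=\mathcal G$.

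Concatenate these paths, reparametrizing them to be flat at the junctions.

**(1)⇒(2) on $\mathbb Z$.** The function $\epsilon(\ell)$ of Lemma 3 can be chosen uniformly along the path. Fix $s_0$, and construct $V$ and $\beta_0$ for $\omega_{s_0}$, with $\ell_0$ large. Put $J=[0,2\ell_1]$. Let $\beta'$ consist of the finitely many gates of $\beta_0$ that affect $\mathcal A_J$.

Every $\omega_s\circ\beta'$ is $(\ell_1,\epsilon_1)$-decoupled. At $s=s_0$, the quantity $\kappa$ of Lemma 6(b) is at most $C\ell_1\epsilon_0^{1/4}+\epsilon_1<1/100$. By continuity, $\kappa<1/100$ for $s$ near $s_0$, so $\omega_s\circ\beta'$ has index $[V]$. Conjugation by an invariant local unitary does not change the index. Thus the index is locally constant along the path.

**(1)⇒(2) on $\mathbb N$.** Let $E_s(A)\in M_k$ be the matrix of the compression of $\pi_s(A)$ to $\mathcal G_s$. Then $E_s\circ\theta_g=\operatorname{Ad}u_s(g)\circ E_s$. Let $L$ be a linear right inverse of $E_{s_0}$. For $s$ near $s_0$,
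$$\operatorname{Ad}u_s(g)=E_s\theta_gL\,(E_sL)^{-1}.$$
So $u_s\to u_{s_0}$ uniformly on $G$.

Choose nearby lifts $v_s(g),v_{s_0}(g)\in SU(k)$. The map $X\mapsto v_s(g)Xv_{s_0}(g)^*$ is a continuous linear representation, since its multiplier is a $k$-th root of unity close to $1$. Averaging $X=1$ over $G$ gives an invertible intertwiner. Its polar part conjugates $u_{s_0}$ to $u_s$, so the conjugacy class is locally constant. ∎

## 7. Stability and finite-range paths

Now $\Gamma=\mathbb Z$, and we call cells sites. The main step is to show that, once the ground state is disentangled, the energy dominates the *number* of excitations.

Let $\varphi_0$ be a pure product state, with vacuum vector $|0\rangle$ at each site. Put
$$N_x=1-|0\rangle\langle0|_x,\qquad N_I=\sum_{x\in I}N_x,\qquad N=\sum_xN_x.$$
A vector in its GNS space is *local* if it is the vacuum outside some interval.

**Lemma 9.** *Let $K(I)\in\mathcal A_I$ be self-adjoint terms, on $\mathbb Z$ or on an interval, with $\|K(I)\|\le M|I|^{-5}$. Suppose $\varphi_0([K,A])=0$ for all local $A$. Then the same derivation is given by self-adjoint terms $h_I\in\mathcal A_I$ with*
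$$h_I|0\rangle_I=0,\qquad\|h_I\|\le4|I|^2\|K(I)\|.$$
*Moreover $\pm h_I\le\|h_I\|N_I$, and $\pm\sum_Ih_I\le CMN$ on local vectors.*

*Proof.* Decompose orthogonally
$$K(I)|0\rangle_I=e_I|0\rangle_I+\sum_{J\subset I}\xi_{I,J}\otimes|0\rangle_{I\setminus J}.$$
Here $J$ runs over subintervals, and $\xi_{I,J}\in\mathcal H_J$ lies in the range of $N_x$ for each endpoint $x$ of $J$. Put
$$h_I=K(I)-e_I-\sum_{J\subset I}\big(|\xi_{I,J}\rangle\langle0|_J+\text{h.c.}\big).$$
This annihilates the vacuum and obeys the norm bound.

Apply the hypothesis to $A=|0\rangle\langle\xi|_J$, with $\xi$ excited at the endpoints of $J$. It gives $\sum_{I\supset J}\xi_{I,J}=0$, so the subtracted non-scalar terms cancel in the sum.

Finally, $\pm h_I\le\|h_I\|(1-|0\rangle\langle0|_I)\le\|h_I\|N_I$, and $\sum_{I\ni x}|I|^{-3}<\infty$. ∎

Call an interaction *$c$-coercive* if $\varphi_0$ is stationary for it and its GNS Hamiltonian $H=\sum_Ih_I$ satisfies $H\ge cN$ on local vectors.

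**Lemma 10.** *Let a gapped system with ground state $\omega$ satisfy (U). For all $E,r,\delta>0$ there is $M$ with the following property. If $\zeta\in\operatorname{dom}H$ is a unit vector with $\langle\zeta,H\zeta\rangle\le E$, then its state differs from $\omega$ by at least $\delta$ on $\mathcal A_{[x-r,x+r]}$ for at most $M$ sites $x$.*

*Proof.* For a state $\chi$ and a local channel $T$, meaning a unital completely positive map acting on finitely many sites, write the energy change as
$$\Delta(\chi,T)=\sum_I\chi\big(T(\Phi(I))-\Phi(I)\big).$$

We claim there are $R,e>0$ such that the following holds. If $|x|\ge R$ and $\chi$ differs from $\omega$ by at least $\delta$ on $[x-r,x+r]$, then some channel on $[x-R,x+R]$ has $\Delta(\chi,T)\le-e$.

Otherwise, take counterexamples $(x_n,\chi_n)$ with $R=n$ and $e=1/n$. Translate $x_n$ to the origin and pass to a subsequence. The translates of $\Phi,\omega,\chi_n$ converge to a limit interaction $\Phi'$ and to states $\omega'\ne\chi'$. The state $\omega'$ is a ground state of $\Phi'$.

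No local channel lowers the $\Phi'$-energy of $\chi'$. Differentiating along local unitary groups shows that $\chi'$ is stationary. Differentiating along the semigroup generated by $X\mapsto A^*XA-\frac12\{A^*A,X\}$ then gives $\chi'(A^*[\Phi',A])\ge0$. So $\chi'$ is a second ground state, contradicting (U). This proves the claim.

Now apply such channels to the state of $\zeta$ in $m$ windows at mutual distance at least $R'$. The energy changes add, except for terms $\Phi(I)$ that meet two windows. By exponential decay, these contribute at most $me/2$ once $R'$ is large, independently of $m$. Local Kraus operators preserve $\operatorname{dom}H$, and $H\ge0$, so $0\le E-me/2$. Every sufficiently separated set of the sites in question outside $[-R,R]$ thus has at most $2E/e$ elements. This bounds their total number. ∎

**Proposition 11.** *Let a gapped system satisfy (U), and let $\sigma$ be a quasi-local automorphism with $\omega\circ\sigma=\varphi_0$. Then $\sigma^{-1}\Phi$ is $c$-coercive for some $c>0$.*

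*Proof.* Work in the representation $\pi\circ\sigma$. By Lemma 9, $H=\sum_Ih_I$ on local vectors, with exponentially decaying $h_I$ that annihilate the vacuum. For an interval $B$, let $H_B\in\mathcal A_B$ be the compression of $H$ to vectors that are the vacuum outside $B$. Then
$$H_B|0\rangle_B=0,\qquad H_B\ge\gamma(1-|0\rangle\langle0|_B). \tag{10}$$

We average over windows, as in Knabe's finite-size criterion [K]. Partition $\mathbb Z$ into blocks $B$ of length $L$, and compare $H$ with $\sum_BH_B$. A term $h_I$ inside one block contributes equally to both. For any other term, the compression to $B$ lies between $\pm\|h_I\|N_{I\cap B}$. Such a term therefore contributes at least $-2\|h_I\|N_I$ to $H-\sum_BH_B$.

An interval $I$ crosses a block boundary for at most $|I|$ of the $L$ possible partitions. Averaging over the partitions gives
$$H\ge\frac1L\sum_{|B|=L}H_B-\frac{C_1}LN,\qquad C_1=2\sup_x\sum_{I\ni x}|I|\,\|h_I\|. \tag{11}$$

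We claim that, for large $L$,
$$H_B\ge\frac{2C_1}LN_B\qquad\text{for all intervals $B$ with }|B|=L. \tag{12}$$
Suppose a unit vector $\zeta\in\mathcal H_B$ violates (12). Both sides annihilate the vacuum, so we may take $\zeta\perp|0\rangle_B$. Extend $\zeta$ by the vacuum outside $B$. By (10),
$$\gamma\le\langle\zeta,H\zeta\rangle<\frac{2C_1}L\langle\zeta,N_B\zeta\rangle\le2C_1 .$$
So $\zeta$ has energy at most $2C_1$, and excitation density at least $\varrho=\gamma/(2C_1)$ in $B$. At least $\varrho L/2$ sites then have $\langle\zeta,N_x\zeta\rangle\ge\varrho/2$.

In the original representation, $N_x$ is the observable $\sigma(N_x)$, whose $\omega$-expectation is zero. By (2), it is within $\varrho/8$ of a contraction in $\mathcal A_{[x-r,x+r]}$, with $r$ independent of $x$ and $L$. The state of $\zeta$ thus differs from $\omega$ by at least $\varrho/4$ on at least $\varrho L/2$ such windows. For large $L$ this contradicts Lemma 10, which proves (12).

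Since $\sum_{|B|=L}N_B=LN$, (11) and (12) give $H\ge(C_1/L)N$. ∎

The next step combines the spectral flow with a relative bound, following the strategy of [BHM, DS].

**Proposition 12.** *For all $c,\nu,M>0$ there is $\varepsilon>0$ with the following property. If $\Phi$ is $c$-coercive, $\|\Phi\|_\nu\le M$ and $\|\Psi\|_\nu\le\varepsilon$, then $\Phi+\Psi$ has a unique ground state, with gap at least $c/2$.*

*Proof. Finite volume.* For an interval $\Lambda$, the compression $H_\Lambda$ satisfies $H_\Lambda\ge cN_\Lambda$ and annihilates the vacuum. Compressing each $h_I$ writes $H_\Lambda$ as an interaction on $\Lambda$ whose $\|\cdot\|_{\nu/2}$ norm is bounded uniformly in $\Lambda$. Put
$$H_\Lambda(s)=H_\Lambda+s\sum_{I\subset\Lambda}\Psi(I),$$
and let $E_s$ be its lowest eigenvalue.

Let $[0,s_*]\subset[0,1]$ be the largest interval on which $E_s$ is simple with gap at least $c/4$. Let $U_s$ be the spectral flow on it. The vacuum is an eigenvector of $U_s^*H_\Lambda(s)U_s-H_\Lambda$, with eigenvalue $E_s$. By (3) and Lemma 9,
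$$U_s^*H_\Lambda(s)U_s-E_s\ge(c-C\varepsilon)N_\Lambda\ge\tfrac c2N_\Lambda \tag{13}$$
for $\varepsilon$ small, independently of $\Lambda$. The gap at $s_*$ is therefore at least $c/2$. Continuity of eigenvalues forces $s_*=1$.

*Infinite volume.* Write $U_\Lambda$ for $U_1$. The automorphisms $A\mapsto U_\Lambda AU_\Lambda^*$ and their inverses satisfy uniform locality bounds, so the images of each local observable form a precompact set. Along a subsequence $\Lambda\uparrow\mathbb Z$, they converge pointwise to an automorphism $\sigma'$ and its inverse.

The finite-volume ground states then converge to the pure state $\omega'=\varphi_0\circ\sigma'^{-1}$. Passing the gap inequality to the limit gives
$$\omega'(A^*[\Phi+\Psi,A])\ge\tfrac c2\big(\omega'(A^*A)-|\omega'(A)|^2\big)$$
for local $A$. So its GNS Hamiltonian $H'$ is nonnegative, with one-dimensional kernel and gap at least $c/2$.

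*Uniqueness.* Let $\chi$ be any ground state of $\Phi+\Psi$. Summing the ground state inequality over Kraus operators shows that no local channel lowers its energy. Apply this to the channel that replaces the state in $\Lambda$ by the ground state of $H_\Lambda(1)$. In one dimension the boundary terms are bounded uniformly in $\Lambda$, so $\chi(H_\Lambda(1))\le E_1+C$. By (13) and passage to the limit,
$$\sum_x\chi(\sigma'(N_x))\le2C/c .$$

In the GNS representation of $\chi\circ\sigma'$, the projections $\prod_{|x|>m}(1-N_x)$ therefore have expectation tending to one. So $\chi\circ\sigma'$ is a norm limit of states that are the vacuum outside an interval. It follows that $\chi$ is given by a density matrix in the GNS representation of $\omega'$.

Ground states form a face, so each eigenvector of this density matrix with nonzero weight defines a ground state. Being stationary, such a vector is an eigenvector of $H'$, with some eigenvalue $\lambda$. It is cyclic, so $H'-\lambda\ge0$, which forces $\lambda=0$. Hence $\chi=\omega'$. ∎

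**Proof of Theorem B.** Apply Proposition 8 with $G$ trivial and $V=\mathbb C$. The dimer state is then a product state $\varphi_0$ on cells, and $\sigma=\alpha_1$ is quasi-local. Grouping into cells does not affect (U). By Proposition 11, $\sigma^{-1}\Phi$ is coercive. Also $\|\sigma^{-1}\Psi\|_{\nu'}\le C\|\Psi\|_\nu$ for some $\nu'>0$. So Proposition 12 applies to $\sigma^{-1}\Phi+\sigma^{-1}\Psi$, whose dynamics is conjugate to that of $\Phi+\Psi$. ∎

**Proof of Theorem C.** Along a path as in the theorem, weak-$*$ limits of ground states are ground states. Uniqueness then makes the ground state continuous in $s$, and Theorem A shows that the index is constant.

Conversely, suppose the indices agree. Use one dimer system for both interactions, with cell size divisible by both periods. Let $\Phi$ be either interaction. Its unique ground state is invariant under $G$ and under translation by one cell. Put $\Phi_s=\alpha_s^{-1}\Phi$, with $\alpha_s$ from Proposition 8.

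There is a depth-two circuit $\sigma_0$, not necessarily symmetric, such that $\varphi_0=\varphi\circ\sigma_0$ is a product state. Its first layer moves $V_x$ and $\bar V_x$ into the left and right halves of cell $x$. Its second layer disentangles each singlet. This circuit is used only for estimates.

By Proposition 11 with $\sigma=\alpha_1\circ\sigma_0$, the interaction $\sigma_0^{-1}\Phi_1$ is coercive. So is $\sigma_0^{-1}\Phi^V$. Indeed, the projection $\sigma_0(N_x)\in\mathcal A_{[x-1,x+1]}$ has zero expectation in $\varphi$, so (6) gives
$$\sigma_0(N_x)\le1-\Pi_{[x-2,x+2]}\le\sum_{y=x-2}^{x+1}(1-p_y).$$
All convex combinations of these two interactions are therefore coercive with a common constant.

Now $\Phi_s\to\Phi_1$ in some $\|\cdot\|_\nu$ as $s\to1$. Fix $s'<1$ close to $1$. By Proposition 12, applied after conjugation by $\sigma_0$, every interaction
$$(1-t)\Phi_{s'}+t\Phi^V=\big[(1-t)\Phi_1+t\Phi^V\big]+(1-t)(\Phi_{s'}-\Phi_1),\qquad t\in[0,1],$$
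has a unique ground state, with a gap uniform in $t$.

Follow $\Phi_s$ for $0\le s\le s'$, and then this segment. The first part conjugates $\Phi$ by invariant periodic circuits of bounded depth and range, so it preserves the gap and uniqueness. Both parts consist of invariant interactions with a common period and a common finite range.

Each of the two given interactions is thus joined to $\Phi^V$. Concatenating the two paths and reparametrizing at the junctions completes the proof. ∎
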